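\documentclass[12pt,leqno,oneside,letterpaper]{amsart}
\usepackage[text={6.5truein,9truein},left=1truein,top=1truein]{geometry}
\usepackage{amssymb,amsmath,enumerate}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{notation}[para]{Notation}
\newtheorem{definition}[para]{Definition}
\newtheorem{definitions}[para]{Definitions}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem{corollary}[para]{Corollary}
\newtheorem{claim}[equation]{}
\numberwithin{equation}{para}

\newcommand\vol{\mathop{\rm vol}}
\newcommand\rank{\mathop{\rm rank}}
\newcommand\FF{{\bf F}}
\newcommand\HH{{\bf H}}
\newcommand\ZZ{{\bf Z}}
\newcommand\RR{{\bf R}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}

\title{Hyperbolic $3$-manifolds with $k$-free fundamental group and linear volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

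\begin{document}

\begin{abstract}
A closed, orientable hyperbolic $3$-manifold with $k$-free fundamental group has volume at least a constant times $k$. The best examples constructed so far were known to be $k$-free only for $k$ up to about the cube root of the volume. We show that the linear rate is the true one. There is a closed hyperbolic $3$-manifold with finite covers in which the first Betti number, the least genus of a surface subgroup, and the least rank of a non-free subgroup are all at least proportional to the degree. These covers have uniformly bounded injectivity radius. We also show that in Guzman's statement about loops of length less than $\log(2k-1)$, the rank bound $k-3$ cannot be replaced by anything smaller than a power of $k$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The purpose of this paper is to determine how large a closed, orientable hyperbolic $3$-manifold has to be when all of its subgroups of small rank are free.

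The \emph{rank} of a group is the least number of elements that generate it. A group is \emph{$k$-free} if each of its subgroups of rank at most $k$ is free, and a manifold will be called $k$-free if its fundamental group is. For $k\ge2$ we write $V_k$ for the infimum of the volumes of closed, orientable, $k$-free hyperbolic $3$-manifolds.

Lower bounds for $V_k$ are central to the program of Culler and Shalen for making Mostow rigidity quantitative. They come from the $\log(2k-1)$ Theorem (\cite{ACCS}, together with \cite{Agol} and \cite{CG}). That theorem shows that a $3$-free manifold has a point through which there is no essential loop of length less than $\log5$, and this gives $V_3\ge3.08$. Culler and Shalen \cite{CS} found, in every $4$-free manifold, a point at which the loops of length less than $\log7$ lie in a cyclic group, and they deduced that $V_4\ge3.44$. Guzman \cite{Guzman} conjectured that every $k$-free manifold has a point at which the loops of length less than $\log(2k-1)$ lie in a subgroup of rank at most $k-3$. She proved this for $k=5$, with a view to volume estimates. Guzman and Shalen later proved the conjecture for all $k$ \cite{GSgeom}, showed that $V_4\ge3.57$ and $V_5\ge3.77$ \cite{GSvol}, and obtained a bound for the rank of $\pi_1(M)$ which gives $V_k>k/168$ \cite{GSratio}.

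It has not been known whether such linear bounds have the right order of magnitude, because $k$-free manifolds of small volume are hard to produce. The existing constructions for large $k$ begin by making the systole (the length of a shortest closed geodesic) large. Belolipetsky \cite{Bel} showed that when the systole $s$ is large, every surface subgroup has genus at least $e^{(1/2-o(1))s}$. He deduced that suitable congruence covers $M$ of arithmetic manifolds are $k$-free with $k\ge(\vol M)^{1/3-o(1)}$. Belolipetsky and D\'oria \cite{BD} obtained a positive exponent, depending on the base, for covers of an arbitrary closed hyperbolic $3$-manifold. As far as we know, $1/3$ is the best exponent on record. Since $s\le\log\vol M+O(1)$, Belolipetsky's inequality cannot give an exponent above $1/2$, and he also showed that congruence covers can have surface subgroups of genus about $(\vol M)^{1/2}$.

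Our main result settles the order of growth of $V_k$.

\begin{theorem}\label{main}
There is a constant $C$ such that $k/168<V_k\le Ck$ for every $k\ge2$.
\end{theorem}

The first inequality is the one due to Guzman and Shalen. The second follows from a statement about the covers of a single manifold. By a \emph{surface subgroup} we mean a subgroup isomorphic to the fundamental group of a closed, orientable surface of positive genus.

\begin{theorem}\label{covers}
There exist a closed, orientable hyperbolic $3$-manifold $M_0$ and a constant $c>0$ with the following property. For every sufficiently large prime $p$, the manifold $M_0$ has a connected cover $M_p$ of degree $n=p(p^2-1)/2$ such that
\begin{enumerate}[(1)]
\item the first Betti number of $M_p$ is at least $n$;
\item every surface subgroup of $\pi_1(M_p)$ has genus greater than $cn$; and
\item $\pi_1(M_p)$ is $k$-free for every $k\le cn$.
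\end{enumerate}
\end{theorem}

The manifolds $M_p$ have short essential loops through every point. This lets us show that the thick and semithick points which exist for $k=3$ and $k=4$ have no analogue for large $k$, and that the rank in Guzman's statement must be allowed to grow polynomially.

\begin{theorem}\label{loops}
The injectivity radii at all points of all the manifolds $M_p$ have a common upper bound. Moreover, there is a constant $a>0$ such that for every sufficiently large $k$ there is a closed, orientable, $k$-free hyperbolic $3$-manifold $M$ with the following property: for each $P\in M$, any subgroup of $\pi_1(M,P)$ containing the classes of all loops of length less than $\log(2k-1)$ has rank at least $k^a$.
\end{theorem}

We build $M_p$ by reflecting a handlebody $H$ in the faces of a polygonal decomposition of its boundary. The copies of $H$ are indexed, up to a factor of $8$, by $G={\rm PSL}_2(\FF_p)$. Some reflections multiply the index on the left and others on the right, and the two kinds commute. A surface subgroup of small genus would give a small, non-trivial, finitely supported mod $2$ cocycle in some covering space of $M_p$. The main step, Proposition \ref{key}, shows that there is no such cocycle.

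After minimizing, a cocycle has two parts. One part runs along the walls of the reflections. It is controlled by the Bourgain--Gamburd theorem \cite{BG}, which makes every wall an expander. The other part crosses copies of $\partial H$ in long curves. We color $\partial H$ at random so that every long curve meets faces leading in many different directions in $G$, and a small subset of $G$ cannot accommodate all of these directions.

Several ingredients are borrowed. The reflection construction is that of Davis \cite{Davis}. Combining left and right multiplication to make a square complex out of expanders is the idea behind the codes of Dinur, Evra, Livne, Lubotzky and Mozes \cite{DELLM} and of Panteleev and Kalachev \cite{PK}; the version with extra binary coordinates appears in work of Leverrier and Z\'emor \cite{LZ}. Playing the local minimality of a small cocycle against expansion is the method of Kaufman, Kazhdan and Lubotzky \cite{KKL} and of Evra and Kaufman \cite{EK}. Our coloring is in the spirit of the nonrepetitive and centered colorings of \cite{AGHR} and \cite{DFMS}. Freedman and Hastings \cite{FH} turned codes into manifolds, in dimension $11$. What is new here is a construction in dimension three, together with an estimate that holds in all covering spaces at once; this is what gives control of singular surfaces.

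The constant $C$ that we obtain is very large, so Theorem \ref{main} says nothing useful for small $k$. Also, $M_0$ is built for the purpose, and we do not address the question raised in \cite{BD} about regular covers of a prescribed manifold.

Section \ref{expanders} contains the facts about $G$ that we need, and Section \ref{construction} the construction. The cocycle estimate is proved in Section \ref{counting}. Theorems \ref{covers} and \ref{main} are deduced in Section \ref{theorem section}, and Theorem \ref{loops} in Section \ref{loop section}.

\section{Expanders and Preliminaries}\label{expanders}

\begin{notation}
Throughout, $p\ge5$ is a prime, $G={\rm PSL}_2(\FF_p)$, and $n=|G|=p(p^2-1)/2$. The group $G$ acts by left translation on the space $\ell^2_0(G)$ of real functions with sum zero. We write $[d]=\{1,\dots,d\}$, and $A+B$ for the symmetric difference of two sets.
\end{notation}

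\begin{definition}
A pair $(\alpha,\beta)$ of elements of $G$ is \emph{$\gamma$-expanding} if
$$\|\alpha f-f\|^2+\|\beta f-f\|^2\ge\gamma\|f\|^2\qquad\hbox{for all }f\in\ell^2_0(G).$$
\end{definition}

\begin{theorem}[{\cite[Theorem 2]{BG}}]\label{BG}
There is a constant $\gamma\in(0,1)$ such that the probability that a uniformly random pair of elements of $G$ is $\gamma$-expanding tends to $1$ as $p\to\infty$.
\end{theorem}

In \cite{BG} this is stated as a bound for the second eigenvalue of a random Cayley graph of ${\rm SL}_2(\FF_p)$. The bound passes to the quotient $G$.

\begin{para}\label{constants}
We fix all our constants now, in the order listed. None of them depends on $p$. Take $\gamma$ from Theorem \ref{BG} and set $h=\gamma/(8+\gamma)$. Choose a positive integer $\Delta$, divisible by $3$, with $h\Delta/3\ge114$. Set
$$\eta=\frac{23^{-30\Delta^3}}{8\Delta^3},\qquad \mu=\frac{\eta}{48\Delta^6},\qquad \varepsilon=\frac{\mu}{3\Delta^2}.$$
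Choose a positive integer $m_0$ with $(1-\gamma/8)^{m_0}\le\mu$, and set $d=8^{m_0}$. Finally, choose a positive integer $\ell$ with
$$6\Delta^3\ell^2\,2^{d^3}(22/23)^\ell\le1.$$
\end{para}

\begin{definition}
A triple $(g_1,g_2,g_3)$ of elements of $G$ is \emph{good} if the pair $(g_1^{-1}g_2,\,g_1^{-1}g_3)$ is $\gamma$-expanding. We denote by $B(g_1,g_2,g_3)$ the graph with vertex set $G\times\{0,1\}$ which has an edge from $(u,0)$ to $(g_iu,1)$ for each $u\in G$ and each $i\in[3]$.
\end{definition}

\begin{lemma}\label{triples}
If $(g_1,g_2,g_3)$ is good, then $B(g_1,g_2,g_3)$ is connected. Furthermore, if $f$ is a non-negative integer-valued function on its vertices with $\sum f\le n/2$, then
$$\sum_{\text{\rm edges }ww'}|f(w)-f(w')|\ge h\sum_wf(w).$$
\end{lemma}

\begin{proof}
Set $\alpha=g_1^{-1}g_2$ and $\beta=g_1^{-1}g_3$. These elements generate $G$, since they fix no non-zero vector of $\ell^2_0(G)$. Connectedness follows.

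By summing over the sets $\{f\ge t\}$, we reduce the inequality to the case where $f$ is the indicator function of a set $(\Omega_0\times\{0\})\cup(\Omega_1\times\{1\})$. The left side is then $E=\sum_i|g_i\Omega_0+\Omega_1|$. Applying the definition of an expanding pair to the function $1_{\Omega_0}-|\Omega_0|/n$, we find
$$\frac{\gamma}{2}|\Omega_0|\le|\alpha\Omega_0+\Omega_0|+|\beta\Omega_0+\Omega_0|=|g_2\Omega_0+g_1\Omega_0|+|g_3\Omega_0+g_1\Omega_0|\le2E.$$
Since $|\Omega_1|\le|\Omega_0|+E$, we get $|\Omega_0|+|\Omega_1|\le(8/\gamma+1)E=E/h$.
\end{proof}

\begin{lemma}\label{elements}
For every sufficiently large $p$ there are elements $g_{i,j}\in G$, for $i\in[\Delta^2]$ and $j\in[d]$, such that
\begin{enumerate}[(1)]
\item for each $i$, the operator $\frac1d\sum_jg_{i,j}$ has norm at most $\mu$ on $\ell^2_0(G)$; and
\item $(g_{i_1,j_1},g_{i_2,j_2},g_{i_3,j_3})$ is good whenever $i_1,i_2,i_3$ are distinct.
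\end{enumerate}
\end{lemma}

\begin{proof}
Take a $\gamma$-expanding pair $(\alpha,\beta)$. The self-adjoint operator $(4+\alpha+\alpha^{-1}+\beta+\beta^{-1})/8$ on $\ell_0^2(G)$ has spectrum in $[0,1-\gamma/8]$. Its $m_0$-th power has the form $\frac1d\sum_js_j$ with $s_j\in G$, and has norm at most $\mu$.

Choose independent uniformly random elements $t_i\in G$, and set $g_{i,j}=t_is_j$. Then (1) holds. Each triple in (2) is uniformly distributed in $G^3$, so by Theorem \ref{BG} it is good with probability tending to $1$. The number of these triples does not depend on $p$, so for large $p$ some choice makes all of them good.
\end{proof}

From now on $p$ is large enough for Lemma \ref{elements} to apply, and the elements $g_{i,j}$ are fixed.

\begin{definitions}\label{involutions}
Let $Y=G\times\{0,1\}^3$. For $g\in G$, the \emph{left involution} of $g$ is the involution of $Y$ which makes the exchanges
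$$(u;0,\nu_2,\nu_3)\longleftrightarrow(gu;1,\nu_2,\nu_3),$$
and the \emph{right involution} of $g$ is the one which makes the exchanges
$$(u;\nu_1,0,\nu_3)\longleftrightarrow(ug^{-1};\nu_1,1,\nu_3).$$
The \emph{neutral involution} changes the coordinate $\nu_3$ and nothing else. Involutions of different kinds commute. Any collection containing at most one involution of each kind generates a group acting freely on $Y$. We say that the left and right involutions of $g_{i,j}$ have \emph{color} $j$.
\end{definitions}

The next lemma orders a small subset of $Y$ so that few short words in these involutions lead backwards.

\begin{lemma}\label{ordering}
Let $X\subset Y$ satisfy $|X|\le\mu n$. Then there are a total order on $X$, and sets $U_v\subset[d]^3$ with $|U_v|\le\eta d^3$ for $v\in X$, with the following property. Suppose that $1\le q\le3$, that $\sigma_1,\dots,\sigma_q$ are left or right involutions of colors $j_1,\dots,j_q$, and that $\sigma_q\cdots\sigma_1v$ belongs to $X$ and does not come after $v$. Then every triple in $[d]^3$ beginning with $j_1,\dots,j_q$ belongs to $U_v$.
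\end{lemma}

\begin{proof}
For $v\in X$, let $U(v,X)$ be the set of triples $(j_1,j_2,j_3)$ for which $\sigma_q\cdots\sigma_1v\in X$ for some $q\in[3]$ and some left or right involutions $\sigma_1,\dots,\sigma_q$ of colors $j_1,\dots,j_q$. It is enough to show that if $X\ne\emptyset$ then $|U(v,X)|\le\eta d^3$ for some $v\in X$. For then we can put this $v$ last, set $U_v=U(v,X)$, and apply induction to $X-\{v\}$.

There are $2\Delta^2$ pairs $\theta$ consisting of a side (left or right) and an index $i\in[\Delta^2]$. Let $P_\theta$ be the operator on $\ell^2(Y)$ obtained by averaging the corresponding involutions of $g_{i,1},\dots,g_{i,d}$. It has norm at most $1$. It preserves the space of functions that are constant on each of the eight slices $G\times\{\nu\}$, and it preserves the orthogonal complement of this space. On the complement its norm is at most $\mu$. This follows from Lemma \ref{elements}(1), on taking adjoints and, for right involutions, conjugating by $u\mapsto u^{-1}$. The projection of $1_X$ to the first space has squared norm at most $|X|^2/n$. Hence for $q\ge1$,
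$$\la P_{\theta_q}\cdots P_{\theta_1}1_X,1_X\ra\le|X|^2/n+\mu|X|\le2\mu|X|.$$
The left side is the average, over all choices of colors, of the number of $v\in X$ that the corresponding word carries into $X$. There are at most $24\Delta^6$ sequences $(\theta_1,\dots,\theta_q)$ with $q\in[3]$. Therefore $\sum_{v\in X}|U(v,X)|\le48\Delta^6\mu\, d^3|X|=\eta d^3|X|$.
\end{proof}

\section{Colored Surfaces and Reflection Manifolds}\label{construction}

\begin{definitions}\label{surface}
Tile $\HH^2$ by reflecting a triangle with angles $\pi/\Delta,\pi/\Delta,\pi/3$. Call the three corresponding types of vertices \emph{left}, \emph{right} and \emph{neutral}, and let $D$ be the diameter of the triangle. The reflection group is residually finite. It therefore has a torsion-free, orientation-preserving subgroup of finite index whose quotient $\Sigma$ has injectivity radius greater than $10\ell D$. We fix this closed, triangulated surface $\Sigma$.

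An edge joining a left vertex to a right vertex is a \emph{rib}, and the other edges are \emph{spokes}. The ribs form a $\Delta$-regular bipartite graph $L$. The star of a neutral vertex is a \emph{hexagon}; it is bounded by six ribs, and each rib lies on two hexagons. A \emph{walk} is a sequence of ribs in which any two consecutive terms, possibly equal, lie on a common hexagon. Thus a term has at most $11$ possible successors. A set of ribs is \emph{connected} if any two of its members are joined by a walk in the set. We use the same terms in any covering surface of $\Sigma$.
\end{definitions}

\begin{lemma}\label{short}
Let $Q$ be a non-empty connected set of fewer than $\ell$ ribs in a covering surface of $\Sigma$. Suppose that every hexagon has an even number of its sides in $Q$. Then there is a finite non-empty set $T$ of left and right vertices such that $Q$ is the set of ribs with exactly one endpoint in $T$, and $|Q|\ge(\Delta-4)|T|$.
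\end{lemma}

\begin{proof}
The hexagons having a side in $Q$ lie in a disk of radius $2(\ell+1)D$, and the concentric disk of radius $10\ell D$ is embedded. In the cell decomposition dual to the one by hexagons, the edges dual to $Q$ form a mod $2$ cycle in the smaller disk. This cycle bounds a union of dual cells in that disk. Let $T$ be the set of centers of these cells. The graph formed by the ribs with both endpoints in $T$ lies in the larger disk. It is simple, planar and bipartite, so it has at most $2|T|$ edges. Hence $|Q|\ge\Delta|T|-4|T|$.
\end{proof}

\begin{definitions}
For a rib $e=xy$ of $\Sigma$, let $N(e)$ be the set of the $2\Delta$ vertices of $L$ adjacent to $x$ or to $y$. It contains $x$ and $y$. Suppose we are given a coloring $\kappa$ of the vertices of $L$ by elements of $[d]$, and a set $U\subset[d]^3$. We say that $e$ is \emph{$U$-marked} if $(\kappa(x_1),\kappa(x_2),\kappa(x_3))\in U$ for some three distinct vertices $x_1,x_2,x_3$ of $N(e)$. A rib of a covering surface is $U$-marked if its image in $\Sigma$ is.
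\end{definitions}

\begin{lemma}\label{coloring}
There is a coloring $\kappa$ with the following property. If $U\subset[d]^3$ satisfies $|U|\le\eta d^3$, and $Q$ is a finite connected set of at least $\ell$ ribs in a covering surface of $\Sigma$, then at most $|Q|/5$ of the ribs in $Q$ are $U$-marked.
\end{lemma}

\begin{proof}
Color the vertices of $L$ independently and uniformly at random. For each walk in $\Sigma$ with $\ell$ terms, consider the event that, for some $U$ with $|U|\le\eta d^3$, the walk contains more than $\ell/15$ distinct $U$-marked ribs.

A vertex belongs to at most $\Delta^2$ of the sets $N(e)$, so each of these sets meets at most $2\Delta^3$ of them. If the event occurs, the walk therefore contains at least $\ell/(30\Delta^3)$ $U$-marked ribs whose sets $N(e)$ are pairwise disjoint. For a fixed $U$, a given rib is $U$-marked with probability at most $8\Delta^3\eta$, and ribs with disjoint sets $N(e)$ are marked independently. There are at most $2^{d^3}$ choices of $U$, and at most $2^\ell$ subsets of the walk. So the event has probability at most
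$$2^{d^3}\,2^\ell\,(8\Delta^3\eta)^{\ell/(30\Delta^3)}=2^{d^3}(2/23)^\ell.$$

The event is determined by the colors on the union of the sets $N(e)$ along the walk. At most $\ell\,11^{\ell-1}$ walks with $\ell$ terms contain a given rib. Hence at most $2\Delta^3\ell^2\,11^\ell$ of the events, including the given one, involve any of these colors. By the choice of $\ell$ in \ref{constants}, the product of this number and the probability bound is at most $1/3$. The Lov\'asz Local Lemma \cite[Chapter 5]{AS} now gives a coloring for which none of the events occurs.

Let $U$ and $Q$ be as in the statement. By going around a spanning tree we get a walk in $Q$ with at most $2|Q|$ terms which contains every rib of $Q$. After repeating its last term if necessary, we can cut it into at most $2|Q|/\ell+1\le3|Q|/\ell$ walks with $\ell$ terms. Each of these lies in a disk that projects injectively to $\Sigma$, and so contains at most $\ell/15$ distinct $U$-marked ribs. The total is at most $|Q|/5$.
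\end{proof}

\begin{para}\label{labels}
Fix a coloring $\kappa$ as in Lemma \ref{coloring}. Also give each vertex $x$ of $L$ a label $\iota(x)\in[\Delta^2]$, in such a way that two distinct vertices with a common neighbor in $L$ have different labels. This can be done greedily, because a vertex shares a neighbor with at most $\Delta(\Delta-1)$ others. Neither $\kappa$ nor $\iota$ depends on $p$.

For a left or right vertex $x$, set $g_x=g_{\iota(x),\kappa(x)}$, and let $\sigma_x$ be the left or right involution of $g_x$ respectively. It has color $\kappa(x)$. For a neutral vertex $x$, let $\sigma_x$ be the neutral involution. By Lemma \ref{elements}(2), the triple $(g_{y_1},g_{y_2},g_{y_3})$ is good whenever $y_1,y_2,y_3$ are distinct neighbors of a vertex in $L$. It is also good when they are the three left vertices of a hexagon.
\end{para}

\begin{para}\label{manifolds}
Let $H$ be any orientable handlebody with $\partial H=\Sigma$. For each vertex $x$ of $\Sigma$, let $F_x\subset\Sigma$ be the closed cell dual to $x$ in the triangulation. We define $M_p$ to be the quotient of $Y\times H$ by the identifications
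$$(v,\xi)\sim(\sigma_xv,\xi)\qquad\hbox{for }\xi\in F_x.$$
The images of the sets $\{v\}\times H$ are the \emph{chambers}. We define $M_0$ in the same way, with the trivial group in place of $G$. It has eight chambers and does not depend on $p$.

A point of $\Sigma$ lies in at most three of the cells $F_x$, and these belong to vertices of different types. By \ref{involutions}, the chambers therefore fit together near any point like the two, four or eight regions into which coordinate planes divide $\RR^3$. So $M_p$ and $M_0$ are closed $3$-manifolds. They are oriented by giving each chamber the sign $(-1)^{\nu_1+\nu_2+\nu_3}$. Forgetting the coordinate in $G$ defines an $n$-fold covering map $M_p\to M_0$. The projection to $H$ defines a retraction of $M_p$ onto each of its chambers.
\end{para}

\begin{lemma}\label{betti}
The manifold $M_p$ is connected, and its first Betti number is at least $n$.
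\end{lemma}

\begin{proof}
By Lemma \ref{triples}, the involutions of the three left vertices of a hexagon act transitively on each subset of $Y$ on which $\nu_2$ and $\nu_3$ are constant. Right and neutral involutions change $\nu_2$ and $\nu_3$. Hence $M_p$ is connected.

Let $N_p$ be the union of the $4n$ chambers with $\nu_3=0$. Then $M_p$ is the double of $N_p$, and so retracts onto it. The surface $\partial N_p$ is made up of the copies of the cells $F_x$ with $x$ neutral. There are at least $4n$ of these; each has six sides, and four meet at each corner. Each therefore contributes $1-3+6/4=-1/2$ to the Euler characteristic, so that $\chi(\partial N_p)\le-2n$. It follows that $b_1(M_p)\ge b_1(N_p)\ge\frac12b_1(\partial N_p)\ge n$.
\end{proof}

\begin{definitions}\label{complex}
Choose a collar $\Sigma\times[0,1]\subset H$ with $\Sigma\times\{0\}=\partial H$, and let $\Sigma^{(1)}$ be the $1$-skeleton of the triangulation. Let $Z_p\subset M_p$ be the image of
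$$Y\times\bigl((\Sigma\times\{1\})\cup(\Sigma^{(1)}\times[0,1])\bigr).$$
It is the preimage of the set $Z_0\subset M_0$ defined in the same way. We regard $Z_p$ as a $2$-complex with the following cells.
\begin{enumerate}[(i)]
\item For each $v\in Y$ there is a copy $\Sigma_v$ of the triangulated surface $\Sigma$. Its cells are said to have \emph{position} $v$.
\item For each vertex $x$ of $\Sigma$ and each pair $\{v,\sigma_xv\}$ there is an edge, called a \emph{bridge} of \emph{shape} $x$. It joins the copies of $x$ in $\Sigma_v$ and $\Sigma_{\sigma_xv}$, and is made from two copies of $\{x\}\times[0,1]$.
\item For each edge $xy$ of $\Sigma$ and each orbit $\{v,\sigma_xv,\sigma_x\sigma_yv,\sigma_yv\}$ there is a $2$-cell, called an \emph{octagon} of \emph{shape} $xy$, made from four copies of $xy\times[0,1]$. Its sides are alternately the four copies of $xy$ in these positions and four bridges. Opposite bridges have the same shape.
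\end{enumerate}
Each component of $M_p-Z_p$ is either the open handlebody inside some $\Sigma_v$, or an open ball made from eight half-open prisms over a triangle of $\Sigma$.

If $Z'$ is a covering space of $Z_p$, we apply all these terms to the cells of $Z'$ by projecting them to $Z_p$. The components of the preimages of the surfaces $\Sigma_v$ are called \emph{sheets}; they are covering surfaces of $\Sigma$. Each vertex of $Z'$ is an endpoint of exactly one bridge, whose other endpoint lies in a different sheet. Each rib is a side of exactly one octagon. A bridge of shape $x$ is a side of exactly one octagon of shape $xy$ for each neighbor $y$ of $x$.
\end{definitions}

\section{Cocycles and Counting Arguments}\label{counting}

In this section all homology and cohomology has coefficients in $\FF_2$. We identify a cellular cochain with its support, and write $\delta$ for the coboundary operator.

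\begin{proposition}\label{key}
Let $Z'$ be any covering space of $Z_p$, and let $z$ be a $1$-cocycle on $Z'$ with $|z|\le\varepsilon n$. Then $z$ is the coboundary of a finite set of vertices.
\end{proposition}

\begin{proof}
Call the left and right vertices of $Z'$ \emph{active}. Call a bridge active if its endpoints are, and an octagon active if its shape is a rib. For a finite set $W$ of active vertices, let $r(W)$ and $b(W)$ be the numbers of ribs and of active bridges in $z+\delta W$, and put
$$\Phi(W)=r(W)+(\Delta-6)\,b(W)+|W|.$$
Choose $W$ so as to minimize $\Phi$, and write $z_1=z+\delta W$, $r=r(W)$ and $b=b(W)$. Since $\Phi(W)\le\Phi(\emptyset)\le\Delta|z|\le\mu n$, we have
\begin{equation}\label{sizes}
r\le\mu n,\qquad b\le n/2,\qquad|W|\le\Delta|z|.
\end{equation}
The ribs and active bridges that belong to $z_1$ will be called \emph{occupied}. As $z_1$ is a cocycle, each hexagon and each active octagon has an even number of occupied sides. Our main task is to show that nothing is occupied.

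\begin{claim}\label{long}
Every maximal connected set of occupied ribs has at least $\ell$ members.
\end{claim}

Suppose that such a set $Q$ has fewer than $\ell$ members. The occupied sides of a hexagon lie in a single maximal connected set, so Lemma \ref{short} applies to $Q$ in its sheet. Let $T$ be the set that it provides. Replacing $W$ by $W+T$ lowers $r$ by $|Q|\ge(\Delta-4)|T|$, and raises each of $b$ and $|W|$ by at most $|T|$. It therefore lowers $\Phi$ by at least $|T|$. This contradiction proves \ref{long}.

Call a rib \emph{bent} if at least two of the following three edges are occupied: the rib itself, and the bridges at its two endpoints. Call an active octagon bent if one of its sides is a bent rib.

\begin{claim}\label{bent}
There are at most $7b$ bent octagons.
\end{claim}

Fix a sheet, and let $T$ be the set of its active vertices whose bridges are occupied. Let $e_1$ be the number of ribs with both endpoints in $T$, and let $e_2$ be the number of occupied ribs with exactly one endpoint in $T$. The sheet contains exactly $e_1+e_2$ bent ribs. Replacing $W$ by $W+T$ changes $r$ by $\Delta|T|-2e_1-2e_2$, lowers $b$ by $|T|$, and raises $|W|$ by at most $|T|$. By minimality,
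$$0\le\Delta|T|-2e_1-2e_2-(\Delta-6)|T|+|T|,$$
so that $e_1+e_2\le\frac72|T|$. The sum of $|T|$ over all sheets is $2b$. Hence there are at most $7b$ bent ribs, and since each lies on only one octagon, \ref{bent} follows.

Consider an active octagon which is not bent and which has an occupied side. No two consecutive bridges on it are occupied, and no occupied rib on it meets an occupied bridge. By parity it is of one of three kinds:
\begin{itemize}
\item \emph{straight}: the occupied sides are two opposite bridges;
\item \emph{mixed}: the occupied sides are one bridge and one of the two ribs disjoint from that bridge;
\item \emph{pure}: the occupied sides are two or four ribs.
\end{itemize}

\begin{claim}\label{few bridges}
We have $b\le r/100$.
\end{claim}

Define an \emph{exit} to be a pair consisting of an active octagon and an occupied bridge on it whose opposite bridge is not occupied. Fix a vertex $x$ of $L$, a value of $\nu_3$, and three distinct neighbors $y_1,y_2,y_3$ of $x$ in $L$. Form a graph whose vertices are the bridges of $Z_p$ of shape $x$ with the given value of $\nu_3$. Its edges are the octagons of shapes $xy_1,xy_2,xy_3$ containing these bridges, each octagon joining its two bridges of shape $x$. This graph is isomorphic to $B(g_{y_1},g_{y_2},g_{y_3})$. (If the $y_i$ are right vertices, the isomorphism uses $u\mapsto u^{-1}$.) The triple is good by \ref{labels}.

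For a vertex $w$ of this graph, let $f(w)$ be the number of occupied bridges of $Z'$ lying over $w$. The octagons of $Z'$ lying over an edge $ww'$ match the bridges over $w$ bijectively with those over $w'$. So they account for at least $|f(w)-f(w')|$ exits whose bridge has shape $x$. By (\ref{sizes}) and Lemma \ref{triples}, the whole graph accounts for at least $h\sum f$ such exits. Now divide the neighbors of $x$ in $L$ into $\Delta/3$ triples, and sum over these triples, over $\nu_3$, and over $x$. We find that there are at least $h\Delta b/3\ge114b$ exits.

A straight or pure octagon has no exit, a mixed one has one, and a bent one has at most two. There are at most $r$ mixed octagons, since each has its own occupied rib. By \ref{bent} we conclude that $114b\le r+14b$, which proves \ref{few bridges}.

\begin{claim}\label{empty}
We have $r=b=0$.
\end{claim}

Let $X\subset Y$ be the set of positions of the occupied ribs. By (\ref{sizes}) we may apply Lemma \ref{ordering}, and we obtain an order on $X$ and sets $U_v$. Call an occupied rib with position $v$ \emph{marked} if it is $U_v$-marked. By \ref{long} and Lemma \ref{coloring}, applied to each maximal connected set of occupied ribs, at most $r/5$ ribs are marked.

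We now bound the number of marked ribs from below. By \ref{bent}, at most $28b$ occupied ribs lie on bent octagons. Divide the others into \emph{clusters} as follows. The occupied ribs of a pure octagon form one cluster. For each occupied bridge, the occupied ribs of all the mixed octagons containing that bridge form one cluster, if there are any. There are at most $r/2$ clusters of the first sort and at most $b$ of the second. In each cluster, choose as \emph{leader} a rib whose position is earliest in the order on $X$.

We assert that a rib which belongs to a cluster and is not its leader is marked. Let $v$ be its position, let $e=xy$ be its image in $\Sigma$, and let $v'$ be the position of the leader. Then $v'\in X$, and $v'$ does not come after $v$. If the cluster comes from a pure octagon, then $v'$ is one of
$$\sigma_xv,\qquad\sigma_yv,\qquad\sigma_y\sigma_xv.$$
Suppose instead that the cluster comes from a bridge, and choose the notation so that the bridge has shape $x$. The given rib is disjoint from the bridge, so the endpoints of the bridge have positions $\sigma_yv$ and $\sigma_x\sigma_yv$. The leader lies on a different octagon containing the bridge, whose shape is $xy'$ for some $y'\ne y$. As the leader is also disjoint from the bridge, $v'$ is one of
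$$\sigma_{y'}\sigma_yv,\qquad\sigma_{y'}\sigma_x\sigma_yv.$$
In every case $v'=\sigma_{x_q}\cdots\sigma_{x_1}v$, where $1\le q\le3$ and $x_1,\dots,x_q$ are distinct vertices of $N(e)$. Extend this list to three distinct vertices of $N(e)$. By Lemma \ref{ordering}, their colors form a triple in $U_v$. This proves the assertion.

Using \ref{few bridges}, we see that the number of marked ribs is at least
$$r-28b-\Bigl(\frac r2+b\Bigr)\ge\frac{21}{100}\,r.$$
Since it is also at most $r/5$, we must have $r=0$. Then $b=0$ as well, and \ref{empty} is proved.

It remains to deal with the spokes and the bridges of neutral shape. Each active vertex meets $2\Delta+1$ edges, so (\ref{sizes}) gives
$$|z_1|\le|z|+(2\Delta+1)\Delta|z|\le3\Delta^2|z|\le\mu n.$$
As $z_1$ contains no rib, the cocycle condition on triangles shows that at each neutral vertex it contains either all six spokes or none. Let $W'$ be the finite set of neutral vertices at which it contains all six, and put $z_2=z_1+\delta W'$. Then $|z_2|\le|z_1|$, and $z_2$ consists entirely of bridges of neutral shape.

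Suppose that $z_2$ contains a bridge, of shape $y$ say. Let $x$ be a left neighbor of $y$. On any octagon of shape $xy$, the cocycle $z_2$ contains both bridges of shape $y$ or neither. Hence the set of positions of the endpoints of the bridges of shape $y$ in $z_2$ is invariant under $\sigma_x$. By \ref{labels} and Lemma \ref{triples}, the involutions of the three left neighbors of $y$ generate a group whose orbits have $2n$ elements. These involutions do not change $\nu_3$, so $|z_2|\ge2n$. This contradiction shows that $z_2$ is empty, and therefore $z=\delta(W+W')$.
\end{proof}

\begin{corollary}\label{cycles}
Let $M'$ be any covering space of $M_p$, and let $Z'\subset M'$ be the preimage of $Z_p$. If a compact set $E\subset M'$ carries a singular cycle representing a non-zero class in $H_2(M')$, then $E$ meets more than $\varepsilon n$ closed edges of $Z'$.
\end{corollary}

\begin{proof}
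By \ref{complex}, every component of $M'-Z'$ is an open ball or a covering space of an open handlebody, and so is homotopy equivalent to a graph. Poincar\'e duality gives $H^1_c(M'-Z')\cong H_2(M'-Z')=0$. By the exact sequence for cohomology with compact supports, the restriction map $H^1_c(M')\to H^1_c(Z')$ is injective. The Poincar\'e dual of the given class therefore has non-zero image in $H^1_c(Z')$.

Let $Z''$ be the union of the closed cells of $Z'$ that are disjoint from $E$. The given class comes from $H_2(M'-Z'')$, so its dual comes from $H^1_c(M'-Z'')=H^1_c(M',Z'')$. Its image in $H^1_c(Z')$ is thus represented by a finite cellular cocycle $z$ all of whose edges meet $E$. This cocycle is not the coboundary of a finite set, so $|z|>\varepsilon n$ by Proposition \ref{key}.
\end{proof}

\section{Theorem and general bound on the volume}\label{theorem section}

We have not yet shown that our manifolds are hyperbolic. This too follows from Corollary \ref{cycles}, whichever handlebody was chosen in \ref{manifolds}. We use the Poincar\'e Conjecture and the Hyperbolization Theorem of Thurston and Perelman. The latter says that a closed, orientable, irreducible $3$-manifold is hyperbolic if its fundamental group is infinite and has no subgroup isomorphic to $\ZZ^2$ (see \cite[Chapter 1]{AFW}).

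\begin{proposition}\label{hyperbolic}
The manifold $M_0$ is hyperbolic.
\end{proposition}

\begin{proof}
The group $\pi_1(M_0)$ is infinite, because the $M_p$ are connected covers of unbounded degree. The universal cover $\widetilde M$ of $M_0$ covers every $M_p$, and the preimage of $Z_p$ in $\widetilde M$ does not depend on $p$. A compact set meets only finitely many edges of this preimage. Letting $p\to\infty$ in Corollary \ref{cycles}, we get $H^1_c(\widetilde M;\FF_2)\cong H_2(\widetilde M;\FF_2)=0$. So $\pi_1(M_0)$ has one end. It is therefore neither infinite cyclic nor a non-trivial free product, and $M_0$ is irreducible. By the Sphere Theorem, $M_0$ is aspherical.

Suppose that $A\le\pi_1(M_0)$ is isomorphic to $\ZZ^2$. Choose a homotopy equivalence from a torus to $\widetilde M/A$, and let $s$ be the number of edges of the preimage of $Z_0$ met by its image. Set $A_p=A\cap\pi_1(M_p)$.

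Take the base point of $M_0$ in the interior of a chamber, and identify its fiber in $M_p$ with $G$. A loop in $M_0$ acts on this fiber by a product of the involutions $\sigma_x$, and hence by a map of the form $u\mapsto gug'$. These maps form a group isomorphic to $G\times G$. Abelian subgroups of ${\rm PSL}_2(\FF_p)$ have order at most $p$, so the image of $A$ in $G\times G$ has order at most $p^2$. Thus $[A:A_p]\le p^2$.

Our map lifts to a homotopy equivalence from a torus to $\widetilde M/A_p$, whose image meets at most $p^2s$ edges. The fundamental class of this torus is non-zero mod $2$. Corollary \ref{cycles} gives $p^2s>\varepsilon p(p^2-1)/2$, which is false for large $p$. So there is no such subgroup $A$, and $M_0$ is hyperbolic.
\end{proof}

We give $M_0$ and its covers the hyperbolic metric. To pass from surface subgroups to freeness we use the following result of Baumslag and Shalen \cite[Appendix]{BS}; see also \cite[Theorem 4.1]{Bel}.

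\begin{theorem}\label{BS}
Let $M$ be a closed, orientable, irreducible $3$-manifold, and let $k$ be a positive integer. If $b_1(M)>k$ and $\pi_1(M)$ has no surface subgroup of genus less than $k$, then $\pi_1(M)$ is $k$-free.
\end{theorem}

We can now prove the first two theorems of the Introduction.

\begin{proof}[Proof of Theorem \ref{covers}]
By \ref{manifolds}, Lemma \ref{betti} and Proposition \ref{hyperbolic}, $M_p$ is a connected $n$-fold cover of the closed, orientable hyperbolic manifold $M_0$, and assertion (1) holds.

Let $2\rho$ be the length of a shortest closed geodesic in $M_0$. By cocompactness there is a number $K$ such that every closed ball of radius $\rho$ in $\HH^3$ meets at most $K$ edges of the preimage of $Z_0$. The same bound then holds in every covering space of $M_0$. Set
$$c=\min\Bigl\{\frac12,\ \frac{\varepsilon\rho^2}{16K}\Bigr\}.$$

Suppose that $\pi_1(M_p)$ has a surface subgroup $\pi_1(S)$ of genus $g$. Then $g\ge2$. Let $M'$ be the corresponding cover of $M_p$. As there are no parabolic elements, the homotopy equivalence $S\to M'$ can be realized by a pleated surface (see \cite[Chapter I.5]{CEG}). In particular, it can be realized by a map $\varphi$ which is $1$-Lipschitz for some hyperbolic metric on $S$. Every essential loop in $S$ then has length at least $2\rho$.

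Choose a maximal $\rho$-separated subset of $S$. The open disks of radius $\rho/2$ about its points are embedded and disjoint, and each has area at least $\pi\rho^2/4$. Since $S$ has area $4\pi(g-1)$, the subset has at most $16(g-1)/\rho^2$ points. The closed balls of radius $\rho$ about their images cover $\varphi(S)$. Now $\varphi(S)$ carries the non-zero element of $H_2(M';\FF_2)$, so Corollary \ref{cycles} gives
$$\varepsilon n<16K(g-1)/\rho^2.$$
Hence $g>cn$, which is assertion (2).

If $k\le cn$, then $b_1(M_p)\ge n>k$ by (1), and every surface subgroup has genus greater than $k$ by (2). So (3) follows from Theorem \ref{BS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $n_p=p(p^2-1)/2$, and let $p_0$ be a prime such that Theorem \ref{covers} applies to all $p\ge p_0$. Given $k\ge2$, let $p\ge p_0$ be the least prime with $cn_p\ge k$. Then $M_p$ is $k$-free. If $p>p_0$ and $p'$ is the preceding prime, Bertrand's postulate gives $n_p\le9n_{p'}<9k/c$. Hence
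$$V_k\le n_p\vol M_0\le\max\{n_{p_0},\,9k/c\}\vol M_0\le Ck$$
for a constant $C$.

For the lower bound, let $M$ be a closed, orientable, $k$-free hyperbolic $3$-manifold with $k\ge2$. Its fundamental group is $2$-free, so by \cite{GSratio} we have $\rank\pi_1(M)<1+167.79\vol M$. The group is not free, so its rank is at least $k+1$. Therefore $V_k\ge k/167.79>k/168$.
\end{proof}

\section{Short loops and a lower bound on $r_M$}\label{loop section}

Guzman \cite{Guzman} defines an invariant $r_M(\lambda)$ as follows. At a point $P$ of $M$, take the maximal cyclic subgroups of $\pi_1(M,P)$ which contain the class of an essential loop of length less than $\lambda$, and consider the least rank of a subgroup containing all of them. Then $r_M(\lambda)$ is the minimum of this rank over $P$. Her conjecture, proved in \cite{GSgeom}, says that $r_M(\log(2k-1))\le k-3$ when $M$ is $k$-free. Theorem \ref{loops} implies that $r_M(\log(2k-1))$ can be as large as $k^a$.

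\begin{proof}[Proof of Theorem \ref{loops}]
The group $\pi_1(H)$ is free, and its rank $g$ is the genus of $\Sigma$, so $g\ge2$. Fix a basis. By compactness there is a number $R$ with the following property. For any point of any chamber of $M_0$, the basis can be transported to that point, along a path in the chamber, so that its elements are represented by loops of length at most $R$ in $M_0$. Chambers lift homeomorphically, so the same is true in every $M_p$. These loops are essential, because $M_p$ retracts onto each chamber. Thus the injectivity radius of $M_p$ is at most $R/2$ at every point, which is the first assertion.

Let $m\ge3$ be odd. Let the first two basis elements act on $\ZZ/m\ZZ$ by $t\mapsto2t$ and $t\mapsto t+1$, and let the others act trivially. Using binary expansions, we can reach any residue from $0$ by a word of length at most $2\lceil\log_2m\rceil$. So the action is transitive and its Schreier graph has diameter at most $4\lceil\log_2m\rceil$. The stabilizer of any residue is therefore generated by words of length at most $8\lceil\log_2m\rceil+1$. The action defines a connected $m$-fold cover $H_m\to H$, and $\pi_1(H_m)$ is free of rank $m(g-1)+1>m$.

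Given $k$, choose $p$ so that $M_p$ is $k$-free. Let $M\to M_p$ be the pullback of $H_m\to H$ under the projection $M_p\to H$. It is a connected finite cover, so $M$ is closed, orientable, hyperbolic and $k$-free. The preimage of each chamber is a copy of $H_m$, and $M$ retracts onto it.

Any point $P\in M$ lies in one of these copies. By the previous two paragraphs, the subgroup $\pi_1(H_m,P)$ of $\pi_1(M,P)$ is generated by classes of loops of length at most $R'\log m$, where $R'$ is independent of $m$, $p$ and $P$. A subgroup of $\pi_1(M,P)$ containing these classes is mapped onto $\pi_1(H_m,P)$ by the retraction, and so has rank greater than $m$. Take $m$ to be the largest odd integer with $R'\log m<\log(2k-1)$. For all sufficiently large $k$ we have $m\ge k^a$, where $a=1/(2R')$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{Tameness of hyperbolic $3$-manifolds}, arXiv:math/0405568.

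\bibitem{AGHR} N. Alon, J. Grytczuk, M. Ha{\l}uszczak and O. Riordan, \emph{Nonrepetitive colorings of graphs}, Random Structures Algorithms 21 (2002).

\bibitem{AS} N. Alon and J. H. Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.

\bibitem{ACCS} J. W. Anderson, R. D. Canary, M. Culler and P. B. Shalen, \emph{Free Kleinian groups and volumes of hyperbolic $3$-manifolds}, J. Differential Geom. 43 (1996).

\bibitem{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{$3$-Manifold Groups}, European Mathematical Society, 2015.

\bibitem{BS} G. Baumslag and P. B. Shalen, \emph{Groups whose three-generator subgroups are free}, Bull. Austral. Math. Soc. 40 (1989).

\bibitem{Bel} M. Belolipetsky, \emph{On $2$-systoles of hyperbolic $3$-manifolds}, Geom. Funct. Anal. 23 (2013); arXiv:1205.5198.

\bibitem{BD} M. Belolipetsky and C. D\'oria, \emph{Free subgroups of $3$-manifold groups}, arXiv:1803.05868.

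\bibitem{BG} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of ${\rm SL}_2(\FF_p)$}, Ann. of Math. (2) 167 (2008), 625--642.

\bibitem{CG} D. Calegari and D. Gabai, \emph{Shrinkwrapping and the taming of hyperbolic $3$-manifolds}, J. Amer. Math. Soc. 19 (2006).

\bibitem{CEG} R. D. Canary, D. B. A. Epstein and P. L. Green, \emph{Notes on notes of Thurston}, in: Fundamentals of Hyperbolic Geometry, London Math. Soc. Lecture Note Ser. 328, 2006.

\bibitem{CS} M. Culler and P. B. Shalen, \emph{Four-free groups and hyperbolic geometry}, J. Topol. 5 (2012); arXiv:0806.1188.

\bibitem{Davis} M. W. Davis, \emph{Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. (2) 117 (1983).

\bibitem{DFMS} M. D\c{e}bski, S. Felsner, P. Micek and F. Schr\"oder, \emph{Improved bounds for centered colorings}, Advances in Combinatorics (2021).

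\bibitem{DELLM} I. Dinur, S. Evra, R. Livne, A. Lubotzky and S. Mozes, \emph{Locally testable codes with constant rate, distance, and locality}, Proc. STOC 2022.

\bibitem{EK} S. Evra and T. Kaufman, \emph{Bounded degree cosystolic expanders of every dimension}, arXiv:1510.00839.

\bibitem{FH} M. Freedman and M. B. Hastings, \emph{Building manifolds from quantum codes}, arXiv:2012.02249.

\bibitem{Guzman} R. K. Guzman, \emph{Hyperbolic $3$-manifolds with $k$-free fundamental group}, arXiv:1201.5911.

\bibitem{GSgeom} R. K. Guzman and P. B. Shalen, \emph{The geometry of $k$-free hyperbolic $3$-manifolds}, arXiv:1802.08350.

\bibitem{GSvol} R. K. Guzman and P. B. Shalen, \emph{Hyperbolic volume, mod $2$ homology, and $k$-freeness}, arXiv:2010.03676.

\bibitem{GSratio} R. K. Guzman and P. B. Shalen, \emph{The ratio of homology rank to hyperbolic volume, I}, arXiv:2110.14847.

\bibitem{KKL} T. Kaufman, D. Kazhdan and A. Lubotzky, \emph{Isoperimetric inequalities for Ramanujan complexes and topological expanders}, Geom. Funct. Anal. 26 (2016).

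\bibitem{LZ} A. Leverrier and G. Z\'emor, \emph{Quantum Tanner codes}, Proc. FOCS 2022.

\bibitem{PK} P. Panteleev and G. Kalachev, \emph{Asymptotically good quantum and locally testable classical LDPC codes}, Proc. STOC 2022.

\end{thebibliography}

\end{document}
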